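\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\def\quot{/\!\!/}
\def\cC{\mathcal C}\def\cI{\mathcal I}\def\cO{\mathcal O}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\PP{\mathbb P}\def\Aff{\mathbb A}
\def\Gm{\mathbb G_m}\def\sG{\mathsf G}
\def\uEnd{\operatorname{\mathcal{E}\mathit{nd}}}
\def\uHom{\operatorname{\mathcal{H}\mathit{om}}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Ind}{Ind}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
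\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Minimality of noncommutative crepant resolutions]{On the minimality of noncommutative crepant resolutions of quotient varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\quot G$ be a good quotient of a smooth variety by a reductive group, and let $\Lambda$ be a noncommutative crepant resolution (NCCR) given by an equivariant vector bundle. \v{S}penko and Van den Bergh embedded the derived category of $\Lambda$ in that of the Kirwan resolution. We extend this to every resolution built from Reichstein transforms with arbitrary smooth centres. When $G$ is abelian and acts generically, we prove that $\Lambda$ is derived equivalent to the crepant GIT resolutions and to every projective crepant resolution. In that case it is also a semi-orthogonal component of every projective resolution to which vector fields lift, and the other components are derived categories of smooth Deligne--Mumford stacks. In particular all toric NCCRs of a Gorenstein toric singularity are derived equivalent, in every dimension.
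\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
We work over an algebraically closed field $k$ of characteristic zero, and $D(-)$ denotes the category of perfect complexes.

An NCCR of a normal Gorenstein variety $Q$ is a Cohen--Macaulay sheaf of algebras which, on affine open sets, has finite global dimension and is the endomorphism ring of a nonzero reflexive module. Van den Bergh conjectured that all crepant resolutions of $Q$, commutative or not, are derived equivalent \cite[Conjecture 4.6]{VdB04}. A stronger expectation, inspired by \cite{Kuz}, is that an NCCR is \emph{minimal}: its derived category should embed in $D(Y)$ for every resolution $Y\to Q$ \cite[\S3.3]{VdBICM}. We consider only geometric resolutions. For counterexamples concerning categorical ones see \cite{Min}.

Let a reductive group $G$ act on a smooth variety $X$ with good quotient $\pi:X\to Q=X\quot G$. Let $\cU\neq0$ be an equivariant vector bundle and put
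\[
\Lambda=(\pi_*\uEnd\cU)^G .
\]
\v{S}penko and Van den Bergh \cite{SVdB} tested minimality of such algebras against one resolution, the stacky resolution of Kirwan \cite{Kirwan}. Under the hypothesis (A) below, their main theorem \cite[Theorems 1.6, 8.15]{SVdB} makes $D(\Lambda)$ a semi-orthogonal component of its derived category and describes the other components. The Kirwan resolution is usually a stack, and far from crepant. Our aim is to replace it by smaller resolutions and by varieties.

\subsection{Assumptions}
We always assume that $X$ has a stable point, that is, a point with closed orbit and finite stabilizer. We write $X^s$ for the stable locus. The following conditions will be used.
\begin{itemize}
\item[(H2)] The complement of $X^s$ has codimension $\ge2$.
\item[(A)] $\Lambda$ is homologically homogeneous (see \S\ref{sec:notation}). Outside a closed subset of codimension $\geq2$, every $x\in X$ is stable and $\cU_x$ contains all irreducible representations of $G_x$.
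\end{itemize}
The second half of (A) combines (H2) with the condition called generation in codimension one in \cite{SVdB}. We call $X$ \emph{generic} if, outside codimension two, its points are stable with trivial stabilizer. If $X$ is generic and $\Lambda$ is an NCCR, then (A) holds \cite[Proposition 7.7]{SVdB}.

\subsection{Reichstein resolutions}
The \emph{Reichstein transform} of $X$ along a smooth invariant closed subset $Z\ne X$ is the semistable part of $\Bl_ZX$; see \S\ref{sec:reich}. A \emph{Reichstein resolution} is a sequence $X_n\to\dots\to X_0=X$ of such transforms for which $G$ has finite stabilizers on $X_n$. The Kirwan resolution is the one whose centres are the loci of maximal stabilizer dimension.

\begin{theorem}[Theorems \ref{thm:emb}, \ref{thm:sod}]\label{thm:A}
Let $X_n\to\dots\to X_0=X$ be any Reichstein resolution, with centres $Z_j\subset X_j$ of codimension $c_j$.
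\begin{enumerate}
\item If $\Lambda$ is an NCCR, or if $\Lambda$ is Cohen--Macaulay and \textup{(H2)} holds, then pullback embeds $D(\Lambda)$ in $D(X_n/G)$.
\item If \textup{(A)} holds, then $D(X_n/G)$ has a semi-orthogonal decomposition consisting of $D(\Lambda)$ and, for each $j$, of $c_j-1$ copies of $D(\Lambda_{Z_j})$. Here $\Lambda_{Z_j}$ is an explicit sheaf of algebras of finite global dimension on $Z_j\quot G$.
\end{enumerate}
\end{theorem}

For Kirwan's centres these are the components found in \cite{SVdB}. Even for those centres, (1) removes the hypothesis (H2) for NCCRs.

\subsection{Minimality for abelian groups}
A centre of codimension one contributes no component in Theorem \ref{thm:A}, although it can change the quotient. This is the starting point for our two main results. For a character $\theta$ of $G$, let $X^\theta$ be the $\theta$-semistable locus relative to $Q$. If $G$ is abelian and $\theta$ is general, then $X^\theta/G$ is a Deligne--Mumford stack. It is a crepant resolution when $X$ is generic and $Q$ is Gorenstein.

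\begin{theorem}[\S\ref{sec:git}]\label{thm:B}
Let $G$ be abelian and assume \textup{(A)}. Then
\[
D(\Lambda)\cong D(X^\theta/G)
\]
for every $\theta$ such that $G$ has finite stabilizers on $X^\theta$. In particular $D(\Lambda)$ does not depend on $\cU$.
\end{theorem}

These are the hypotheses of \cite[Theorem 1.6]{SVdB}, and the conclusion is now an equivalence. To pass from stacks to varieties, call a resolution $f:Y\to Q$ \emph{equivariant} if all local vector fields on $Q$ lift to $Y$. The functorial resolution is equivariant \cite[Corollary 4.7]{GKK}, and so is every crepant resolution (see \S\ref{sec:var}).

\begin{theorem}[\S\ref{sec:var}]\label{thm:C}
Let $G$ be abelian, let $X$ be generic and let $\Lambda$ be an NCCR. Let $Y\to Q$ be a projective resolution by a smooth variety. Assume that it is equivariant, or that $X$ is a representation and $Y\to Q$ is toric. Then $D(Y)$ has a semi-orthogonal decomposition in which one component is $D(\Lambda)$ and the others are derived categories of smooth Deligne--Mumford stacks. If $Y$ is crepant, then $D(Y)\cong D(\Lambda)$.
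\end{theorem}

An NCCR of an affine toric variety is called \emph{toric} if it is given by a sum of reflexive modules of rank one. In the Cox presentation, which is generic, these modules come from characters. We therefore obtain the following.

\begin{corollary}\label{cor:toric}
Let $Q$ be an affine Gorenstein toric variety with a fixed point. All toric NCCRs of $Q$ are derived equivalent. Their derived category embeds in that of every toric resolution which is projective over $Q$.
\end{corollary}

For a representation, Theorem \ref{thm:B} comes from Reichstein transforms along the coordinate hyperplanes. For general $X$ this gives only local equivalences, which depend on an ordering of the coordinates. We correct them by wall-crossings until they glue. That this is possible is a combinatorial statement about paths in graphs of chambers (Lemma \ref{lem:paths}).

\subsection{Earlier work and remaining questions}
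The derived equivalence in Corollary \ref{cor:toric} was known in dimension three \cite{VdB04}, and for weakly symmetric torus representations \cite{SVdBtoric}. For particular NCCRs attached to quasi-symmetric representations, the equivalence with GIT quotients is due to Halpern-Leistner and Sam \cite{HLS}. P\u{a}durariu \cite{Pad} embeds certain possibly non-crepant resolutions of symmetric stacks in the Kirwan resolution.

The proof of Theorem \ref{thm:A} follows the plan of \cite{SVdB}, with a generation argument in the spirit of \cite{Orlov}. The passage from Theorem \ref{thm:B} to Theorem \ref{thm:C} is a relative form of Kawamata's toric minimal model program \cite{Kaw}, carried out with the wall-crossing theorem of \cite{BFK,HL}.

We do not prove the full minimality conjecture. Theorem \ref{thm:C} for nonabelian groups would contain the derived McKay correspondence for projective crepant resolutions in all dimensions. We also leave open arbitrary non-equivariant resolutions, and NCCRs which do not come from vector bundles on $X$.

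\section{Notation and conventions}\label{sec:notation}
Modules are right modules, $X/G$ is the quotient stack, and pullbacks of complexes are derived. The character group of $G$ is $X(G)$. Cohen--Macaulay always means maximal Cohen--Macaulay.

We call $\Lambda$ \emph{homologically homogeneous} if it is Cohen--Macaulay and has global dimension $\dim Q$ on affine open sets. Cohen--Macaulay $\Lambda$-modules are then locally projective \cite[Proposition 2.17]{IW}.

The functor $-\otimes^L_\Lambda\cU:D(\Lambda)\to D(X/G)$ is fully faithful, and we write $\cC(\cU)$ for its essential image. If $Q$ is affine, this is the thick subcategory generated by $\cU$. In general, $F$ belongs to $\cC(\cU)$ if and only if $(\pi_*\uHom(\cU,F))^G$ is perfect over $\Lambda$ and the evaluation map to $F$ is an isomorphism. This condition is \'etale local on $Q$.

Perfect complexes, with their usual enhancement, satisfy \'etale descent. The components of an object in a semi-orthogonal decomposition are unique up to contractible choice, so they descend as well. Hence, for globally defined functors commuting with base change, full faithfulness and semi-orthogonal decompositions may be checked \'etale locally on $Q$; compare \cite{AE}.

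\section{Generalities}

\subsection{Linear models}\label{sec:charts}
Let $x\in X$ have closed orbit. Its \emph{linear model} is the triple
\[
(H,N,U)=(G_x,\ T_xX/T_x(Gx),\ \cU_x).
\]
We put $S=k[N]$, $R=S^H$ and $A=(\End U\otimes S)^H$. By Luna's slice theorem there is a pointed affine variety $Q'$ with \'etale maps $Q\leftarrow Q'\to\Spec R$, sending the marked point to $\pi(x)$ and to the origin, over which $(X/G,\cU)$ and $(N/H,U\otimes\cO_N)$ become isomorphic \cite[\S4.4, Lemma 4.6]{SVdB}. We call $Q'$ a \emph{chart}.

Every point of $N$ can be rescaled so that it lies over the image of $Q'$. So each linear model of $N$ is also one of $X$, and our local hypotheses on $X$ and $\Lambda$ hold on all of $N$.

Suppose that $x$ lies on a smooth invariant closed subset $Z$ of codimension $c>0$. Choose the equivariant coordinates on the slice so that those lifting the conormal space of $Z$ vanish on $Z$. After shrinking the chart, $Z$ corresponds to $N_0$ in a decomposition of $H$-representations
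\begin{equation}\label{eq:split}
N=N_0\oplus N_1,\qquad \dim N_1=c>0 .
\end{equation}
Given any decomposition \eqref{eq:split}, we grade $S$, $R$ and $A$ by placing $N_i^*$ in degree $i$. No condition is imposed on the action of $H$ on $N_0$.

\subsection{Duality}
Let $R\Gamma_+$ be local cohomology along $R_+=R_{>0}$. For a bounded complex $M$ of finitely generated graded $R$-modules, each $R\Gamma_+(M)_j$ has finitely generated cohomology over $R_0$, and it vanishes for $j\gg0$. Graded local duality (see \cite[Appendix A]{SVdB}) gives
\begin{equation}\label{eq:locdual}
R\Gamma_+(M)_j=0\iff \RHom_R(M,\omega_R)_{-j}=0 .
\end{equation}

Put $\omega_A=\Hom_R(A,\omega_R)$. The canonical bundle of $N/H$ is $\epsilon\otimes\cO_N$ for a character $\epsilon$ of $H$, with generator in degree $c$. Under (H2), duality for $N^s/H\to N^s\quot H$ gives an isomorphism of graded bimodules
\begin{equation}\label{eq:omega}
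\omega_A\cong \Hom_{H,S}(U\otimes S,\,U\otimes\epsilon\otimes S)(-c).
\end{equation}
This is shown at the end of the proof of \cite[Lemma 6.1]{SVdB}. The isomorphism is canonical, so it respects the grading attached to any decomposition \eqref{eq:split}.

\begin{lemma}\label{lem:A}
Assume \textup{(A)}.
\begin{enumerate}
\item In each linear model, $U\otimes\epsilon$ and $U$ have the same irreducible constituents. In particular $\epsilon$ has finite order.
\item If all stabilizers are finite, then $\cC(\cU)=D(X/G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the method of \cite[Lemma 7.9]{SVdB}. Let $\cV$ be an equivariant bundle for which $P=(\pi_*\uHom(\cU,\cV))^G$ is Cohen--Macaulay. Then $P$ is locally projective, so $P\otimes_\Lambda\cU\to\cV$ is a map of vector bundles. By (A) it is an isomorphism in codimension one, hence everywhere. Thus $\cV$ is a summand of a sum of copies of $\cU$, locally over $Q$.

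By \eqref{eq:omega} this applies to $U\otimes\epsilon\otimes\cO_N$. So tensoring with $\epsilon$ permutes the finite set of constituents of $U$, which proves (1). If the stabilizers are finite, it applies to every $\cV$ on every chart, which proves (2).
\end{proof}

\section{Reichstein transforms with arbitrary centres}\label{sec:reich}
Let $Z\subset X$ be smooth, closed and invariant, with ideal $\cI$. We assume that it has pure codimension $c>0$. This is harmless, since disjoint invariant closed sets have disjoint images in $Q$.

Let $X^R\subset\Bl_ZX$ be the set of points at which some invariant section of some $\cI^n$, $n>0$, defined locally over $Q$, is nonzero as a section of $\cO(n)$. This is the Reichstein transform, or saturated blow-up, of \cite{ER}. It has the good quotient
\[
Q^R=\Proj\bigoplus_{n\ge0}(\pi_*\cI^n)^G,
\]
which is projective and birational over $Q$. The construction commutes with \'etale base change on $Q$ and changes nothing over $Q\setminus\pi(Z)$.

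Write $\xi:X^R\to X$ for the projection, and $i:E\to X^R$ and $p:E\to Z$ for the maps from the exceptional divisor. Thus $\cO(1)=\cO(-E)$. Choose $n>0$ such that $\cO(n)$ descends to a relatively ample line bundle on $Q^R$. As in \cite{SVdB}, put
\[
\cU^R=\bigoplus_{j=0}^{n-1}(\xi^*\cU)(j),\qquad \Lambda_Z=(\pi_*\uEnd(\cU|_Z))^G .
\]
If $Q$ is affine, ampleness shows that the bundles $(\xi^*\cU)(j)$, $j\in\ZZ$, generate $\cC(\cU^R)$ as a thick subcategory.

In a linear model, with $\Gm$ scaling $N_1$, we have
\begin{equation}\label{eq:linear}
E=(N\setminus V(R_+))/\Gm,\qquad N^R=\Spec_E\bigoplus_{j\ge0}\cO_E(j).
\end{equation}

\begin{lemma}\label{lem:inherit}\leavevmode
\begin{enumerate}
\item Each linear model of $(X^R,\xi^*\cU)$ becomes a linear model of $(X,\cU)$ after restriction to a normal subgroup of finite index.
\item If $(X,\cU)$ satisfies \textup{(A)}, then so does $(X^R,\cU^R)$.
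\end{enumerate}
\end{lemma}

\begin{proof}
We may work in a linear model. For $g\in R_m$ with $m>0$, let $L=\{g=1\}\subset N$. The saturated open sets $N_g^R=\Spec(S_g)_{\ge0}$ cover $N^R$, and there are $H$-equivariant $\mu_m$-torsors
\[
\alpha:L\times\Gm\to N_g,\qquad \beta:L\times\Aff^1\to N^R_g .
\]
The map $\alpha$ is the base change of the \'etale cover $t^m=g$ of $\Spec R_g$. Hence the linear models of $L\times\Gm$, and so also those of $L\times\Aff^1$, are linear models of $N$. The finite \'etale map $\beta$ identifies slices and matches closed orbits with closed orbits. Moreover $H_y$ is normal in $H_{\beta(y)}$ with cyclic quotient. This proves (1).

If (A) holds on $N$, then by means of $\alpha$ it holds on $L$, and hence on $L\times\Aff^1$. The bundle $\beta_*(U\otimes\cO)$ has the same local additive closure as $\cU^R$. Its endomorphism ring is the skew group ring of $\mu_m$ over $(A/(g-1))[t]$, which is homologically homogeneous. Its fibre at $\beta(y)$ contains $\Ind_{H_y}^{H_{\beta(y)}}U$. If $y$ is stable and $U$ contains all irreducible representations of $H_y$, this fibre contains all those of $H_{\beta(y)}$. This proves (2).
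\end{proof}

\section{The embedding}
In a linear model put $U_E=U\otimes\cO_E$. By \eqref{eq:linear} there is a distinguished triangle
\begin{equation}\label{eq:triangle}
R\Gamma_+(A)\to A\to\bigoplus_{j\in\ZZ}\RHom_{E/H}(U_E,U_E(j))\to ,
\end{equation}
and the part of the third term in degrees $\ge0$ is $\RHom_{N^R/H}(U\otimes\cO,U\otimes\cO)$. So $\xi^*$ is fully faithful on $\cC(U\otimes\cO_N)$ exactly when
\begin{equation}\label{eq:neg}
R\Gamma_+(A)_{\ge0}=0 .
\end{equation}

\begin{theorem}\label{thm:emb}
Assume that $\Lambda$ is an NCCR, or that $\Lambda$ is Cohen--Macaulay and \textup{(H2)} holds. Then pullback along any sequence of Reichstein transforms is fully faithful on $\cC(\cU)$.
\end{theorem}

\begin{proof}
Consider the property that \eqref{eq:neg} holds for every linear model and every decomposition \eqref{eq:split}. It makes $\xi^*$ fully faithful on $\cC(\cU)$ for every centre. It passes from $(X,\cU)$ to $(X^R,\xi^*\cU)$ by Lemma \ref{lem:inherit}(1), because local cohomology commutes with taking invariants under a finite group. So it suffices to verify the property for $X$.

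In both cases $A$ is Cohen--Macaulay. By \eqref{eq:locdual} we must show that $\omega_A$ lives in positive degrees. Under (H2) this follows from \eqref{eq:omega}.

If $\Lambda$ is an NCCR, then $R$ is Gorenstein and $A$ is Azumaya in codimension one. The reduced trace gives a graded isomorphism $A\cong\Hom_R(A,R)$, so $\omega_A\cong A\otimes_R\omega_R$. Both $N\quot H$ and $N^R\quot H$ have rational singularities \cite{Boutot}. Hence $R\Gamma(N^R/H,\cO)=R$, which is \eqref{eq:neg} for the trivial representation. Thus $\omega_R$ lives in positive degrees, and so does $\omega_A$.
\end{proof}

\section{Semi-orthogonal decomposition}
Define $\Phi_m(F)=i_*(p^*F(-m))$ for $F\in\cC(\cU|_Z)\cong D(\Lambda_Z)$.

\begin{proposition}\label{prop:step}
Assume \textup{(A)}. Then $\Lambda_Z$ has finite global dimension, the functors $\Phi_1,\dots,\Phi_{c-1}$ are fully faithful, and
\[
\cC(\cU^R)=\langle\,\Phi_{c-1}\cC(\cU|_Z),\dots,\Phi_1\cC(\cU|_Z),\ \xi^*\cC(\cU)\,\rangle .
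\]
In particular, if $Z$ is a divisor, then $\xi^*:\cC(\cU)\to\cC(\cU^R)$ is an equivalence.
\end{proposition}

\begin{proof}
Generators and the morphisms between them are compatible with affine \'etale base change, so we work in a linear model. There $\Lambda_Z=A_0$. The degree zero part of a projective resolution in nonnegatively graded $A$-modules is a projective resolution over $A_0$. Hence $A_0$ has finite global dimension.

\emph{Morphisms.} Write $U(j)=U\otimes\cO_{N^R}(j)$. By \eqref{eq:locdual}, \eqref{eq:omega} and \eqref{eq:triangle},
\begin{equation}\label{eq:homE}
\RHom_{E/H}(U_E,U_E(j))=A_j\qquad(j>-c).
\end{equation}
So $\RHom(U(0),i_*U_E(-m))=0$ for $1\le m<c$. There is an exact sequence
\begin{equation}\label{eq:divisor}
0\to U(1-l)\to U(-l)\to i_*U_E(-l)\to0 .
\end{equation}
For $1\le l\le m<c$, it identifies $\RHom(i_*U_E(-l),i_*U_E(-m))$ with the fibre of a map $A_{l-m}\to A_{l-m-1}=0$. This fibre is zero for $l<m$, and is $A_0$ for $l=m$. Full faithfulness and semi-orthogonality follow.

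\emph{Generation.} By \eqref{eq:divisor}, the components lie in $\cC(\cU^R)$ and generate a thick subcategory containing $U(0),\dots,U(1-c)$. We show that it contains every $U(j)$.

Put $M=A(j)$, and let $F$ be the cone of $R\Gamma_+(M)_{\ge0}\to M_{\ge0}$. The complex $F$ has bounded, finitely generated cohomology in degrees $\ge0$. It is perfect, because $A$ has finite global dimension. By construction $R\Gamma_+(F)_{\ge0}=0$, so by \eqref{eq:locdual}
\[
\RHom_A(F,\omega_A)=\RHom_R(F,\omega_R)
\]
lives in degrees $\ge1$. By \eqref{eq:omega} and Lemma \ref{lem:A}(1), $A(-c)$ is a graded summand of a sum of copies of $\omega_A$. Therefore $\RHom_A(F,A)$ lives in degrees $\ge1-c$.

It follows that $F\otimes^L_AA_0$ lives in degrees $\ge0$ and that its $A_0$-dual lives in degrees $\ge1-c$. So it lives in degrees $0,\dots,c-1$. Represent $F$ by a bounded complex of graded projective modules, and filter this complex by the degree of the generators. The subquotients for degrees outside $[0,c-1]$ are contractible. Thus $F$ lies in the thick subcategory generated by $A,\dots,A(1-c)$.

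Finally apply $-\otimes^L_A(U\otimes S)$, pass to $E/H$, and pull back along $N^R\to E$. This functor sends $A(l)$ to $U(l)$ and kills $R_+$-torsion complexes. So it sends $F$ to $U(j)$, as required.
\end{proof}

\begin{theorem}\label{thm:sod}
Assume \textup{(A)}, and let $X_n\to\dots\to X_0=X$ be a Reichstein resolution with centres $Z_j\subset X_j$ of codimension $c_j$. Put $\cU_0=\cU$ and $\cU_{j+1}=\cU_j^R$, and form $\Lambda_{Z_j}$ from $\cU_j$. Then $D(X_n/G)$ has a semi-orthogonal decomposition whose components are $D(\Lambda)$ and $c_j-1$ copies of each $D(\Lambda_{Z_j})$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:inherit}(2), Proposition \ref{prop:step} applies at every step. By Lemma \ref{lem:A}(2), $\cC(\cU_n)=D(X_n/G)$.
\end{proof}

\begin{remark}
In \cite[Corollary 8.10]{SVdB}, the decomposition for one Kirwan step is stated for all Cohen--Macaulay $\Lambda$. Generation needs more than that. For the conifold and $\cU=\cO_X$, it would imply that $\cO$ and $\cO(1,1)$ generate $D(\PP^1\times\PP^1)$. We have not used that statement. Proposition \ref{prop:step} proves generation under the hypotheses of their main theorem.
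\end{remark}

\section{Crepant GIT resolutions for abelian groups}\label{sec:git}
From now on $G$ is abelian. Embed it in a torus $T$ and replace $X$ by $T\times^GX$. This does not change the quotient stack, so we assume $G=T$.

\subsection{Strata and walls}
This subsection and the next apply to any smooth $T$-variety with a good quotient and a stable point.

For $q\in Q$ choose $x$ in the closed orbit over $q$. The \emph{stratum} of $q$ is the pair $s(q)=(H_s,Z_s)$, where $H_s$ is the identity component of the stabilizer of $x$ and $Z_s$ is the connected component of $X^{H_s}$ through $x$. There are finitely many strata. Write $t\le s$ if $Z_t\supset Z_s$; then $H_t\subset H_s$.

We have $q\in\pi(Z_t)$ if and only if $t\le s(q)$. So the sets
\[
Q_s=\{q\in Q: s(q)\le s\}
\]
are open, they cover $Q$, and
\begin{equation}\label{eq:overlap}
Q_s\cap Q_{s'}=\bigcup_{t\le s,\ t\le s'}Q_t .
\end{equation}

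Put $V_s=X(H_s)\otimes\RR$, and let $B_s\subset V_s$ be the set of weights of the conormal bundle of $Z_s$. It spans $V_s$. For $t\le s$, the set $B_t$ consists of the nonzero restrictions of elements of $B_s$. When $s$ is fixed we write $K_t=\ker(V_s\to V_t)$.

\begin{lemma}\label{lem:lattice}
The map $t\mapsto K_t$ is an order-reversing bijection from $\{t\le s\}$ to the set of linear subspaces $K\subset V_s$ which are generated as cones by $K\cap B_s$. In particular any $t,t'\le s$ have a greatest lower bound $t\wedge t'$, and $K_{t\wedge t'}=K_t+K_{t'}$.
\end{lemma}

\begin{proof}
Let $H'\subset H_s$ be a subtorus, and let $Z'$ be the component of $X^{H'}$ containing $Z_s$. The pair $(H',Z')$ is a stratum if and only if $Z'$ has a stable point for $T/H'$. Since $Z'$ is irreducible, this can be tested in a linear model at a point with stratum $s$. There it says that $N^{H'}$ has a stable point for $H_s/H'$. This means that its weights generate $X(H_s/H')\otimes\RR$ as a cone. The last assertion holds because a sum of two such subspaces is again one.
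\end{proof}

A \emph{wall} of $V_s$ is a hyperplane spanned by elements of $B_s$. A \emph{chamber} is a connected component of the complement of the walls. By Lemma \ref{lem:lattice}, the preimages of the walls of $V_t$ are exactly the walls of $V_s$ containing $K_t$. So each chamber $C$ of $V_s$ maps into a chamber $r_t(C)$ of $V_t$.

A point lies in $X^\theta$ if some function of weight $n\theta$, $n>0$, defined locally over $Q$, does not vanish there. In a linear model with eigencoordinates, this says that the restriction of $\theta$ lies in the cone generated by the weights of the nonvanishing coordinates. Suppose that $\theta|_{H_s}$ lies in a chamber $C$. Then the part of $X^\theta/T$ over $Q_s$ is a Deligne--Mumford stack $\cY_C$ which depends only on $C$. Its restriction to $Q_t$ is $\cY_{r_t(C)}$.

\subsection{Wall-crossing}\label{sec:wall}
The walls of all the $V_s$ pull back to finitely many hyperplanes in $X(T)\otimes\RR$. Let $\theta_0$ be a character on exactly one of them, say $\lambda^\perp$ with $\lambda$ a primitive cocharacter. Let $\theta_\pm$ be small rational perturbations of $\theta_0$ with $\pm\langle\lambda,\theta_\pm\rangle>0$.

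Let $F$ be the fixed locus of $\lambda$ in $X^{\theta_0}$. By the description of semistability above, $F/(T/\lambda)$ is a smooth Deligne--Mumford stack. Moreover, the complements of $X^{\theta_\pm}$ in $X^{\theta_0}$ are the attracting and repelling loci of $F$.

Let $\eta_+$ and $-\eta_-$ be the sums of the positive and of the negative $\lambda$-weights on the conormal bundle of $F$. They are locally constant on $F$. Let $\cW_\pm\subset D(X^{\theta_0}/T)$ consist of the complexes whose restriction to $F$ has $\lambda$-weights in $[0,\eta_\pm)$. We use the following results from \cite[\S\S2, 4]{HL} and \cite[\S3]{BFK}. They are stated there for quasi-projective varieties, which suffices because they are local over $Q$.
\begin{itemize}
\item[(W1)] The restrictions $\cW_\pm\to D(X^{\theta_\pm}/T)$ are equivalences.
\item[(W2)] If $\eta_--\eta_+$ is a constant $m\ge0$, then $\cW_-$ has a semi-orthogonal decomposition into $\cW_+$ and $m$ copies of $D(F/(T/\lambda))$.
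\end{itemize}

\subsection{Lexicographic chambers}
For the rest of this section assume (A). By Lemma \ref{lem:A}(1), the weights of $H_s$ in a linear model sum to zero. So $\eta_+=\eta_-$ for every wall, and (W1) gives a \emph{wall-crossing equivalence}. To make it unambiguous, we choose once and for all one element of each pair $\pm\lambda$ of primitive cocharacters of $T$.

Call a chamber of $V_s$ \emph{lexicographic} if it contains
\begin{equation}\label{eq:lex}
-(\beta_1+\varepsilon\beta_2+\dots+\varepsilon^{m-1}\beta_m)
\end{equation}
for all small $\varepsilon>0$, where $\beta_1,\dots,\beta_m$ is some sequence in $B_s$ spanning $V_s$. Every spanning sequence defines such a chamber. If $C$ is lexicographic, then so is $r_t(C)$. In toric terms these chambers give pulling triangulations.

\begin{proposition}\label{prop:lex}
If $C$ is a lexicographic chamber of $V_s$, then restriction is an equivalence $\cC(\cU|_{\pi^{-1}Q_s})\to D(\cY_C)$.
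\end{proposition}

\begin{proof}
We check this on a chart at a point with stratum $t\le s$. Since $r_t(C)$ is lexicographic, we may assume $t=s$. Choose a linear $H$-eigenfunction $x_j$ on $N$ whose $H_s$-weight is $\beta_j$.

Blowing up the divisor $\{x_1=0\}$ does nothing. An invariant element of $(x_1)^n$ is $x_1^n$ times a function of the opposite weight. Hence the Reichstein transform along this divisor is the semistable locus for $-\beta_1$. The next transform, along $\{x_2=0\}$, is the semistable locus for $-\beta_2$ relative to the new quotient. This is the semistable locus for $-\beta_1-\varepsilon\beta_2$.

Continuing, we obtain $\cY_C$ as a Reichstein resolution all of whose centres are divisors. Now apply Theorem \ref{thm:sod}.
\end{proof}

If $X$ is a representation of the original group $G$, then $Q=Q_s$ for the stratum of the origin. Proposition \ref{prop:lex} and wall-crossing then prove Theorem \ref{thm:B}. In general there is no reason for a single character to be lexicographic for all strata.

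\subsection{Compatible paths}
Let $\sG_s$ be the following connected graph. Its vertices are the chambers of $V_s$ and one more vertex $*$. Two chambers are joined if exactly one wall separates them, and $*$ is joined to each lexicographic chamber.

For $t\le s$, the map $r_t$ extends to a simplicial map $\sG_s\to\sG_t$ fixing $*$. It collapses the edges whose wall does not contain $K_t$. These maps are compatible with composition. We consider paths up to homotopy with fixed endpoints.

\begin{lemma}\label{lem:section}
For $t\le s$ there is a simplicial map $\sigma_t:\sG_t\to\sG_s$ fixing $*$ such that $r_t\sigma_t=\mathrm{id}$ and, for every $t'\le s$, the map $r_{t'}\sigma_t$ factors through $r_{t\wedge t'}:\sG_t\to\sG_{t\wedge t'}$.
\end{lemma}

\begin{proof}
Order the set $B_s\cap K_t$, which spans $K_t$. Let $v\in K_t$ be the corresponding vector \eqref{eq:lex}, with $\varepsilon$ small. It lies only on the walls which contain $K_t$.

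For a chamber $C$ of $V_t$, let $\sigma_t(C)$ be the chamber of $V_s$ which lies over $C$ and has $v$ in its closure. Its side of a wall containing $K_t$ is prescribed by $C$. Its side of any other wall is that of $v$. So $\sigma_t$ preserves adjacency of chambers. If $C$ is lexicographic, then so is $\sigma_t(C)$: list $B_s\cap K_t$ first, followed by lifts of a sequence defining $C$. Thus $\sigma_t$ is simplicial, and $r_t\sigma_t=\mathrm{id}$.

The chamber $r_{t'}\sigma_t(C)$ is determined by the sides of the walls containing $K_{t'}$. It therefore depends on $C$ only through the walls containing $K_t+K_{t'}=K_{t\wedge t'}$. This gives the factorization on vertices. The induced map on $\sG_{t\wedge t'}$ is simplicial, because $r_{t\wedge t'}$ has a simplicial section by the first part of the proof.
\end{proof}

The next proof is modelled on Moore's proof that simplicial groups are Kan complexes.

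\begin{lemma}\label{lem:paths}
Let $\theta\in X(T)$ lie on no wall, and let $C_s$ be the chamber containing $\theta|_{H_s}$. There are paths $\gamma_s$ from $*$ to $C_s$ in $\sG_s$, one for each stratum, such that $r_t\gamma_s=\gamma_t$ whenever $t\le s$.
\end{lemma}

\begin{proof}
We use induction on $s$. List the strata below $s$ as $t_1,\dots,t_m$, with smaller strata first. Start with any path $\gamma$ from $*$ to $C_s$. Suppose that $r_{t_j}\gamma=\gamma_{t_j}$ for $j<l$, and put $t=t_l$.

Let $\delta$ be the loop at $*$ in $\sG_t$ which follows $\gamma_t$ and returns along $r_t\gamma$. For every $u<t$ the loop $r_u\delta$ is trivial, since both paths map to $\gamma_u$. Replace $\gamma$ by the path which follows first $\sigma_t\delta$ and then $\gamma$. The new path maps to $\gamma_t$ in $\sG_t$.

For $j<l$ we have $t\not\le t_j$, so $t\wedge t_j<t$. By Lemma \ref{lem:section} the loop $r_{t_j}\sigma_t\delta$ is trivial. Hence the earlier equalities are preserved. After $m$ steps we obtain $\gamma_s$.
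\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Since the stabilizers on $X^\theta$ are finite, a small perturbation of $\theta$ does not change $X^\theta$. So we assume that $\theta$ lies on no wall. Put $\cY=X^\theta/T$. We write $f$ for the structure map of any of our stacks to $Q$.

Attach the category $D(\cY_C)$ to a chamber $C$ of $V_s$, and the category $\cC(\cU|_{\pi^{-1}Q_s})$ to $*$. Proposition \ref{prop:lex} and wall-crossing attach an equivalence to each edge of $\sG_s$. These equivalences are made from restriction functors and their inverses. They commute with passage to open subsets of $Q_s$, and they are the identity over the stable locus. Over $Q_t$, the equivalence of an edge becomes that of its image in $\sG_t$. It becomes the identity if the edge is collapsed, because $X^{\theta_0}$ and $X^{\theta_\pm}$ then agree over $Q_t$.

Call an object \emph{marked} if it is equipped with an isomorphism with $\cU$ on $X^s/T$. Each edge induces a bijection on isomorphism classes of marked objects. Transporting $\cU$ along the path $\gamma_s$ of Lemma \ref{lem:paths} gives a marked object $\cT_s\in D(\cY|_{Q_s})$ with the following properties.
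\begin{enumerate}
\item[(a)] $Rf_*R\uEnd(\cT_s)$ is a sheaf, which the marking identifies with $\Lambda|_{Q_s}$.
\item[(b)] $\cT_s$ generates the derived category of $\cY$ over each affine open subset of $Q_s$.
\item[(c)] For $t\le s$, the restriction of $\cT_s$ to $Q_t$ is isomorphic to $\cT_t$ as a marked object.
\end{enumerate}

Consider two marked objects satisfying (a) which are isomorphic, as marked objects, locally on $Q$. Then $Rf_*R\uHom$ between them is a torsion-free sheaf in degree zero. So their local marked isomorphisms are unique and patch to a global one.

We now glue the $\cT_s$, adding one open set $Q_s$ at a time. By (c), \eqref{eq:overlap} and the last paragraph, the object already built agrees with $\cT_s$ on the overlap. Two complexes which agree on the overlap of two open sets can always be glued. We obtain a marked perfect complex $\cT$ on $\cY$.

By (a) we have $Rf_*R\uEnd(\cT)=\Lambda$, since the local identifications agree on the stable locus. By (b) and tilting theory, $Rf_*R\uHom(\cT,-):D(\cY)\to D(\Lambda)$ is an equivalence locally on $Q$. Hence it is an equivalence.
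\end{proof}

\section{Resolutions by varieties}\label{sec:var}
Let $X$ be generic, let $\Lambda$ be an NCCR, and let $f:Y\to Q$ be as in Theorem \ref{thm:C}. Let $E_1,\dots,E_r$ be its exceptional prime divisors. Since $Q$ is Gorenstein with rational singularities, we have
\[
K_Y=f^*K_Q+\sum_j a_jE_j,\qquad a_j\ge0 .
\]
Every crepant resolution is equivariant. Indeed, its tangent bundle is $\Omega_Y^{\dim Y-1}\otimes f^*\omega_Q^{-1}$, whose direct image is reflexive by \cite[Theorem 1.4]{GKKP}.

\subsection{A relative Cox construction}
Since $X$ is generic, it is a $T$-torsor over an open subset of $Q$, after removing subsets of codimension $\ge2$ from $X$ and from $Q$. A rational section of this torsor gives a homomorphism $\chi\mapsto D_\chi$ from $X(T)$ to the Weil divisors of $Q$, with
\[
\pi_*\cO_X=\bigoplus_{\chi\in X(T)}\cO_Q(D_\chi).
\]

Any Weil divisor on $Q$ defines a line bundle on $X/T$. Replacing $X$ by the associated $\Gm$-torsor, and $T$ by $T\times\Gm$, does not change the stack. So we may assume that some $D_\chi$ is the pushforward of an $f$-ample divisor.

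Let $\widetilde D_\chi$ be the strict transform of $D_\chi$. Put $T'=T\times\Gm^r$ and
\[
X'=\Spec_Q\bigoplus_{(\chi,n)\in X(T)\times\ZZ^r}f_*\cO_Y\Big(\widetilde D_\chi+\sum_j n_jE_j\Big).
\]

\begin{lemma}\label{lem:cox}
$X'$ is a smooth variety.
\end{lemma}

\begin{proof}
Suppose first that $f$ is equivariant. Take a chart $Q\leftarrow Q'\to\Spec R$ and $H$-eigencoordinates $x_1,\dots,x_d$ on $N$. As $N$ is generic, $\Spec R$ is a toric variety with class group $X(H)$ and Cox ring $k[N]$. On $Q'$, the sheaf $\cO_Q(D_\chi)$ is generated by the monomials of weight $\chi|_H$. Shrink $Q'$ so that every component of every $E_j\times_QQ'$ meets the fibre over the marked point. Let $w$ be the valuation of such a component.

An $H$-invariant vector field $\partial$ on $N$ induces a vector field on $Q'$, which lifts to $Y\times_QQ'$. The lift is tangent to the exceptional divisors, because its formal flow covers a formal flow on $Q'$ and so preserves the exceptional locus. Hence
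\begin{equation}\label{eq:deriv}
w(\partial g)\ge w(g)\qquad(g\in R).
\end{equation}
Taking $\partial=x_i\,\partial/\partial x_i$ shows that the valuation ideals of $w$ in $R$ are monomial. So $w$ lies over the valuation of a toric exceptional divisor.

We claim that this toric divisor is determined by $E_j$. Let $g=x_{i_1}\cdots x_{i_l}$ be an invariant monomial. Lift the weights of its factors to characters $\chi_1,\dots,\chi_l$ of $T$ with sum zero, and put
\[
J=\cO_Q(D_{\chi_1})\cdots\cO_Q(D_{\chi_l})\subset\cO_Q .
\]
On $Q'$, this ideal is generated by the products $m_1\cdots m_l$, where $m_h$ is a monomial with the same weight as $x_{i_h}$. Up to a nonzero scalar, such a product is obtained from $g$ by applying the invariant vector fields $m_h\,\partial/\partial x_{i_h}$ in turn. By \eqref{eq:deriv}, $w(g)=w(J)=\operatorname{ord}_{E_j}(J)$. This proves the claim.

Let $\widetilde Q\to\Spec R$ be a proper toric modification extracting exactly the toric divisors just found. Each of them is normal and has connected fibres over its image. After shrinking $Q'$, their pullbacks to $Q'$ are therefore irreducible. By the claim, each $E_j\times_QQ'$ is empty or irreducible. Moreover $Y\times_QQ'$ and $\widetilde Q\times_{\Spec R}Q'$ are isomorphic in codimension one.

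The resulting homomorphism $X(T')\to\Cl(\widetilde Q)$ is surjective, because its image contains each exceptional divisor and maps onto $X(H)$. Let $H'\subset T'$ be the subgroup dual to $\Cl(\widetilde Q)$. Over $Q'$, the scheme $X'$ is the pullback of $T'\times^{H'}\Spec\operatorname{Cox}(\widetilde Q)$. The Cox ring of $\widetilde Q$ is a polynomial ring \cite{Cox}, so $X'$ is smooth and of finite type.

In the toric case of Theorem \ref{thm:C}, the last paragraph applies directly with $Q'=Q$ and $\widetilde Q=Y$.
\end{proof}

\subsection{Crossing walls towards the canonical character}
\begin{proof}[Proof of Theorem \ref{thm:C}]
The variety $X'$ has good quotient $Q$ under $T'$, and it is generically a torsor. We identify two of its GIT quotients.

Let $\theta_Y\in X(T')$ correspond to an $f$-ample divisor. Let $g$ be a section of a positive multiple of that divisor over an affine open subset of $Q$. Then $Y_g$ is affine, and $X'_g$ is a $T'$-torsor over it. Hence
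\[
X'^{\,\theta_Y}/T'=Y .
\]
By construction $X'$ is the relative affinization of this torsor, so the complement of the torsor has codimension $\ge2$. It follows that the canonical bundle of $X'/T'$ is, up to a pullback from $Q$, the line bundle whose sections are the functions of weight $\kappa=(0,a_1,\dots,a_r)$. In the notation of \S\ref{sec:wall} this gives
\begin{equation}\label{eq:kappa}
\eta_--\eta_+=\langle\lambda,\kappa\rangle
\end{equation}
for every wall of $X'$.

Next let $z_j$ be the function on $X'$ given by the canonical section of $\cO_Y(E_j)$. We have $f_*\cO_Y(\sum n_jE_j)=\cO_Q$ for $n_j\ge0$. So if all $n_j$ are positive, the semistable locus for $(0,n)$ is
\[
\{z_1\cdots z_r\ne0\}=X\times\Gm^r .
\]
Take $n_j=a_j+\varepsilon$, and then make a much smaller general rational perturbation. We obtain $\theta'$, lying on no wall and arbitrarily close to $\kappa$, with $X'^{\,\theta'}/T'=X^\theta/T$ for a general $\theta$. By Theorem \ref{thm:B}, the derived category of this stack is $D(\Lambda)$.

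Perturb $\theta_Y$ inside the ample cone so that the segment from $\theta_Y$ to $\theta'$ crosses one wall at a time. Orient each crossed wall so that $\langle\lambda,\theta_Y\rangle<0<\langle\lambda,\theta'\rangle$. Since $\theta'$ is close to $\kappa$, we have $\langle\lambda,\kappa\rangle\ge0$. By \eqref{eq:kappa}, (W1) and (W2), each crossing splits off $\langle\lambda,\kappa\rangle$ copies of the derived category of a smooth Deligne--Mumford stack. This gives the decomposition. If $Y$ is crepant, then $\kappa=0$ and every crossing is an equivalence.
\end{proof}

\section{Examples}

\subsection{The conifold}
Let $\Gm$ act on $\Aff^4$ with coordinates $x_1,x_2,y_1,y_2$ of weights $1,1,-1,-1$. Let $\Lambda$ be the NCCR given by the characters $0$ and $1$. Each of the following centres gives a Reichstein resolution in one step.
\begin{itemize}
\item The origin gives the Kirwan resolution, with the six extra exceptional objects found in \cite[\S10]{SVdB}.
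\item The plane $x_1=x_2=0$ gives the blow-up of the singular point. There is one extra component, and $\Lambda_Z$ is the Kronecker algebra.
\item The hyperplane $x_1=0$ gives a small resolution, with no extra component.
\end{itemize}

\subsection{A nonabelian example}
Let $G=\mathrm{SL}(V)$ with $\dim V=2$, and let $X=V^{2m+1}$ with $m\ge2$. Then $Q$ is the cone over $\mathrm{Gr}(2,2m+1)$, and $\bigoplus_{i<m}\operatorname{Sym}^iV$ gives an NCCR \cite[\S1.4]{SVdB17}. In the Kirwan resolution, the complement of $D(\Lambda)$ consists of $m(4m+1)$ exceptional objects.

Take instead the centre $Z=0\times V^{2m}$. Then $X^R$ parametrizes tuples together with a line which contains the first vector but not all the others. The group acts freely on $X^R$, and $X^R/G$ is a vector bundle over $\PP^{2m-1}$. So $X^R/G$ is a resolution by a variety, and Theorem \ref{thm:A} gives
\[
D(X^R/G)=\langle D(\Lambda_Z),D(\Lambda)\rangle .
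\]

\end{document}
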